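\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}
\hypersetup{colorlinks=true, urlcolor=blue, linkcolor=blue, citecolor=red}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\rank}{rank}
\newcommand{\vol}{\mathrm{vol}}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}

\title{The smallest periodic triangulations of $\R^n$ have $n^{n/2}e^{O(n)}$ simplices}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We show that the least number of $\Z^n$-orbits of $n$-simplices in a $\Z^n$-periodic triangulation of $\R^n$, with curved simplices allowed, lies between $(c\sqrt n)^n$ and $(C\sqrt n)^n$ for absolute constants $c,C>0$. The previous lower bound, obtained by Avvakumov and Karasev from the tensor rank of the determinant, was about $e^n$.

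The lower bound is local and survives without periodicity: a triangulation of $\R^n$ whose simplices are uniformly bounded has a vertex lying in at least $(c\sqrt n)^n$ simplices of dimension $n$. So does any complex with a non-zero product of $n$ real cohomology classes of degree one. By a similar argument, every triangulation of the $n$-torus has exponentially many vertices.

For the upper bound we triangulate the $n$-cube, without adding vertices, into at most $\pi^n\sqrt{n!}$ simplices, which is optimal up to an exponential factor. It follows that the tensor rank of the $n\times n$ determinant is at most $(2\pi)^n\sqrt{n!}$.
\end{abstract}

\maketitle

\section{Main results}

By a \emph{triangulation} of a space we mean a homeomorphism between this space and a simplicial complex. We also use \emph{simplicial cell complexes}. These are glued from embedded simplices by affine identifications of faces, and two simplices are allowed to meet in a union of several faces. A triangulation of $\R^n$ is \emph{$\Z^n$-invariant}, or \emph{periodic}, if the integer translations act on it by simplicial automorphisms. Its simplices may be curved; if they are all straight, the triangulation is \emph{geometric}.

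Let $N(n)$ be the least number of $\Z^n$-orbits of $n$-simplices in a $\Z^n$-invariant triangulation of $\R^n$. We want to know how fast $N(n)$ grows.

The staircase triangulation gives $N(n)\leq n!$. In the other direction, Avvakumov and Karasev \cite[Theorem 1.5]{AK} proved that
\begin{equation}
\label{equation:AK}
N(n)\geq \rank_\R({\det}_n),
\end{equation}
where $\rank_\R({\det}_n)$ is the least number of decomposable tensors in $(\R^n)^{\otimes n}$ whose sum is the determinant. This rank is at least $\frac{n^{n-1}}{(n-1)!}\approx \frac{e^n}{\sqrt{2\pi n}}$ by a result of Han, Ju, and Kim \cite{HJK}. For triangulations of the torus $T^n=\R^n/\Z^n$ one can also estimate the number of $n$-simplices through the Betti numbers, see \cite[Theorem 4.4]{GMP}, and the outcome is again exponential in $n$. It was suggested in \cite{AK} that the truth is superexponential.

Our main result confirms this, and determines $N(n)$ up to an exponential factor:

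\begin{theorem}
\label{theorem:main}
For every $n\geq 1$ we have
\[
\frac{1}{n+1}\left(\frac{4\sqrt n}{e^2}\right)^n\leq N(n)\leq (2\pi)^n\sqrt{\frac{n!}{n+1}}.
\]
The upper bound comes from a geometric triangulation.
\end{theorem}

So $\ln N(n)=\frac n2\ln n+O(n)$. More precisely, for large $n$ the ratio $N(n)^{1/n}/\sqrt n$ stays between $0.54$ and $3.82$; we do not know whether it has a limit. Our lower bound is larger than $\frac{n^{n-1}}{(n-1)!}$ for all $n\geq 27$.

We deduce the lower bound from a statement about general spaces, which should be compared with the case of degree one classes in \cite[Theorem 1.3]{AK}.

\begin{theorem}
\label{theorem:cup}
Let $X$ be a topological space with classes $\alpha_1,\ldots,\alpha_n\in H^1(X;\R)$ such that
\[
\alpha_1\smile\alpha_2\smile\ldots\smile\alpha_n\neq 0.
\]
Then in any simplicial cell complex homeomorphic to $X$ some vertex lies in at least $\left(\frac{4\sqrt n}{e^2}\right)^n$ simplices of dimension $n$.
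\end{theorem}

The conclusion concerns a single vertex, so it makes sense for triangulations of $\R^n$ with no symmetry at all. It remains true for them, with a smaller constant:

\begin{theorem}
\label{theorem:bounded}
In any triangulation of $\R^n$ whose (possibly curved) simplices have uniformly bounded diameters, some vertex lies in at least $\left(\frac{2\sqrt n}{e^2}\right)^n$ simplices of dimension $n$.
\end{theorem}

\begin{remark}
The same bound follows for triangulations of closed $n$-manifolds of non-positive sectional curvature, since the inverse exponential map of the universal cover is a $1$-Lipschitz homeomorphism onto $\R^n$. The assumption on the diameters cannot be dropped. The boundary of the union of the $(n+1)$-simplices $[i,i+1,\ldots,i+n+1]$, $i\geq 0$, is homeomorphic to $\R^n$ and has only $O(n^2)$ top-dimensional simplices at each vertex.
\end{remark}

Our method also applies to the number of vertices. K\"uhnel and Lassmann \cite{KL} triangulated $T^n$ with $2^{n+1}-1$ vertices. This is conjectured to be the minimum, and the case $n=3$ was recently settled in \cite{LLN}. For large $n$ the best lower bound so far is $\exp(\Omega(\sqrt n))$, due to Frick, Hosseini, Myzelev, Narnapatti, and Vasileuski \cite{FHMNV}. They also show that $\exp(O(\sqrt n))$ vertices are enough for $\R P^n$. The torus turns out to need exponentially many:

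\begin{theorem}
\label{theorem:vertices}
Let $X$ be as in Theorem~\ref{theorem:cup}. Then in any triangulation of $X$ some vertex has at least $(27/16)^{n/4}>1.139^n$ neighbors. In particular, the least number of vertices in a triangulation of $T^n$ is $\exp(\Theta(n))$.
\end{theorem}

In Section~\ref{section:constructions} we obtain the upper bound in Theorem~\ref{theorem:main} by reflecting a small triangulation of the cube. The smallest previously known triangulations of the $n$-cube, found by Orden and Santos \cite{OS}, have $O(0.816^n\, n!)$ top-dimensional simplices. Glazyrin \cite{Glazyrin} proved that at least $(n+1)^{(n-1)/2}$ are necessary if no vertices are added. We match his bound up to an exponential factor:

\begin{theorem}
\label{theorem:cube}
The cube $[0,1]^n$ has a geometric triangulation with the vertex set $\{0,1\}^n$ and with at most $\pi^n\sqrt{\frac{n!}{n+1}}$ simplices of dimension $n$.
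\end{theorem}

Together with \eqref{equation:AK}, the upper bound on $N(n)$ gives new information about the determinant.

\begin{corollary}
For every $n\geq 1$ we have $\rank_\R({\det}_n)\leq (2\pi)^n\sqrt{\frac{n!}{n+1}}$.
\end{corollary}

The earlier upper bounds were the Bell number $B_n$ \cite{HGJ} and its refinement $B_n-2^{n-1}+n+1$ \cite{JCK}; both are $n^{n-o(n)}$. Our lower bounds make no use of tensor rank, and we leave open whether $\rank_\R({\det}_n)$ itself is superexponential.

\section{Proofs}

We begin with an outline. We cut the complex by an almost minimal hypersurface, cut this hypersurface by an almost minimal hypersurface in it, and continue until only a finite set is left. For topological reasons this set is not empty. Along the way we follow a quantity $\lambda$, which is a kind of volume per vertex. At the start $\lambda$ is at most $D/n!$, where $D$ is the largest number of $n$-simplices at a vertex. At the end it is at least $\frac1{n+1}$. If the area is minimized with a suitable weight, then each cut multiplies $\lambda$ by at most $O(\sqrt n)$, and so $D\geq n!/O(\sqrt n)^n$.

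The descent through minimal hypersurfaces, with weights given by first eigenfunctions, is due to Schoen and Yau \cite{SY1,SY2}. Guth \cite{Guth} used almost minimal hypersurfaces and the coarea formula to prove a systolic inequality for tori. Papasoglu \cite{Papasoglu} replaced cycles by separating sets, as we do here, and a discrete form of his argument was applied to counting vertices in \cite{ABHK}. What we add to this scheme is the quantity $\lambda$ and the estimates for it.

All complexes below are locally finite simplicial cell complexes of dimension at most $n$. A \emph{polyhedron} in such a complex is a subset meeting every simplex in a finite union of convex polytopes. A function is \emph{PL} if it is continuous and piecewise affine on every simplex.

For a vertex $v$, let $\phi_v$ be its barycentric coordinate: it is affine on the simplices, equals $1$ at $v$, and vanishes at the other vertices. For a set of vertices $S$ put $\phi_S=\sum_{v\in S}\phi_v$. We give each simplex the Euclidean metric $\sum_v d\phi_v^2$ and write $\vol_d$ for the $d$-dimensional volume, $\vol_0$ being the counting measure. An $n$-simplex then has volume $\sqrt{n+1}/n!$. Put
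\[
L:=\frac{\sqrt{n+1}}{2}.
\]
If the values $a_i$ of an affine function at the vertices of a simplex lie in an interval of length $1$ with midpoint $a$, then the squared norm of its gradient is at most $\sum_i(a_i-a)^2\leq L^2$. In particular, every $\phi_S$ is $L$-Lipschitz on every simplex. This is the source of the factor $\sqrt n$.

\begin{definition}[Volume per vertex]
For a polyhedron $Y$, let $V(Y)$ be the set of vertices $v$ such that $\phi_v$ is not identically zero on $Y$. We extend a function $f\colon V(Y)\to(0,\infty)$ to $Y$ by taking the geometric mean
\[
G_f(y):=\prod_{v\in V(Y)}f(v)^{\phi_v(y)},
\]
and we write $f(S)=\sum_{v\in S}f(v)$. If $Y$ is compact and $\dim Y\leq d$, then we put
\[
\lambda_d(Y):=\sup_f\frac{1}{f(V(Y))}\int_Y G_f\,d\vol_d,
\]
with the convention $\lambda_d(\emptyset)=0$.
\end{definition}

The supremum is finite because $G_f\leq\sum_v f(v)\phi_v$ by the AM--GM inequality. We first estimate it at the two ends of the descent.

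\begin{lemma}
\label{lemma:ends}
If every vertex of a finite complex $K$ lies in at most $D$ simplices of dimension $n$, then $\lambda_n(K)\leq\frac{D}{n!\sqrt{n+1}}$. If $Y$ is a non-empty finite set, then $\lambda_0(Y)\geq\frac1{n+1}$.
\end{lemma}

\begin{proof}
The integral of $\phi_v$ over an $n$-simplex containing $v$ is $\frac{1}{n!\sqrt{n+1}}$, so the first claim follows from $G_f\leq\sum_v f(v)\phi_v$. For the second, pick $y\in Y$. Let $f=1$ at the vertices with $\phi_v(y)>0$, of which there are at most $n+1$, and let $f$ tend to $0$ at the other vertices. Then $G_f(y)=1$ throughout.
\end{proof}

The next lemma supplies the weight. It plays the role of the Perron--Frobenius theorem.

\begin{lemma}
\label{lemma:weight}
Let $Y$ be a non-empty compact polyhedron with $\dim Y\leq d$, and let $\epsilon>0$. Then there is $w\colon V(Y)\to(0,\infty)$ such that
\[
\int_Y\phi_vG_w\,d\vol_d\leq(\lambda_d(Y)+\epsilon)\,w(v)\quad\text{for all }v\in V(Y).
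\]
\end{lemma}

\begin{proof}
Put $F(f)=\int_YG_f\,d\vol_d$ and $\eta=\epsilon/|V(Y)|$. On the open simplex of positive functions with $f(V(Y))=1$ the function $F$ is smooth and bounded. Hence $F(f)+\eta\sum_v\ln f(v)$ attains its maximum there, at some point $w$. Let $\mu$ be the Lagrange multiplier. Since $f(v)\frac{\partial G_f}{\partial f(v)}=\phi_vG_f$, we have
\[
\int_Y\phi_vG_w\,d\vol_d+\eta=\mu\, w(v)\quad\text{for all }v\in V(Y).
\]
Summation over $v$ gives $\mu=F(w)+\epsilon\leq\lambda_d(Y)+\epsilon$.
\end{proof}

Conversely, inequalities of this kind bound $\lambda$ from above. It is essential for us that they still do so when $\phi_S$ is replaced by the smaller function $\phi_S^2$.

\begin{lemma}
\label{lemma:square}
Let $Z$ be a compact polyhedron with $\dim Z\leq k$. Suppose that $w\colon V(Z)\to(0,\infty)$ and $B\geq 0$ satisfy
\[
\int_Z\phi_S^2\,G_w\,d\vol_k\leq B\,w(S)\quad\text{for all }S\subseteq V(Z).
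\]
Then $\lambda_k(Z)\leq\frac e2B$.
\end{lemma}

\begin{proof}
Write a given positive function $f$ as $f=wg$, and let $S_s=\{v: g(v)>s\}$. Fix $y\in Z$. Divide $(0,1)$ into intervals of lengths $\phi_v(y)$, listed so that $g(v)$ does not increase, and let $g^*$ be the step function equal to $g(v)$ on the interval of $v$. Then $\{g^*>s\}$ is an initial interval of length $\phi_{S_s}(y)$, and the integral of $2t$ over it is $\phi_{S_s}(y)^2$. By Fubini's theorem and Jensen's inequality,
\[
\int_0^\infty\phi_{S_s}(y)^2\,ds=\int_0^12t\,g^*(t)\,dt\geq\exp\left(\int_0^1\ln(2t)\,dt+\int_0^1\ln g^*(t)\,dt\right)=\frac2e\,G_g(y).
\]
Multiply this by $G_w(y)$ and integrate over $Z$. As $G_f=G_wG_g$, we get
\[
\frac2e\int_ZG_f\,d\vol_k\leq B\int_0^\infty w(S_s)\,ds=B\sum_vw(v)g(v)=B\,f(V(Z)).\qedhere
\]
\end{proof}

We can now make one cut. Part (a) below is used for Theorem~\ref{theorem:cup}, and part (b) for Theorem~\ref{theorem:bounded}.

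\begin{lemma}
\label{lemma:cut}
Let $Y$ be a non-empty polyhedron in a complex $K$, with $\dim Y\leq d$ and $d\geq 1$. Let $x\colon K\to\R$ be affine on the simplices and proper on $Y$. Suppose that $w\colon V(Y)\to(0,\infty)$ satisfies $\inf w>0$ and
\[
\int_Y\phi_vG_w\,d\vol_d\leq A\,w(v)\quad\text{for all }v\in V(Y).
\]
Call a PL function $h\colon K\to\R$ a \emph{cut} if $hx>0$ wherever $|x|$ is large enough and the compact polyhedron $Z_h:=Y\cap\{h=0\}$ has dimension at most $d-1$. Then for any $\epsilon>0$:
\begin{itemize}
\item[(a)] There is a cut $h$ with $\lambda_{d-1}(Z_h)\leq\frac e2LA+\epsilon$.
\item[(b)] If $x$ varies by at most $1$ on each simplex, then there is a cut $h$ such that $hx>0$ wherever $|x|\geq1$, and $\lambda_{d-1}(Z_h)\leq eLA+\epsilon$.
\end{itemize}
\end{lemma}

\begin{proof}
In case (a) call every cut \emph{admissible}, and in case (b) only those with $hx>0$ wherever $|x|\geq1$. For a generic $t\in(-1,1)$ the function $x-t$ is admissible. For $E\subseteq Y$ let $m(E)=\int_EG_w\,d\vol_{d-1}$ be its weighted area. Take $\delta>0$ and choose an admissible $h$ for which $m(Z_h)$ is within $\delta$ of the infimum. Put $Z=Z_h$.

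Let $S\subseteq V(Z)$ be non-empty. Define two PL functions $u^+$ and $u^-$ by
\[
u^\pm=\phi_S\quad\text{in case (a)},\qquad u^\pm=\min\bigl(\phi_S,\max(0,1\pm x)\bigr)\quad\text{in case (b)}.
\]
In both cases they have compact support, are $L$-Lipschitz on each simplex, and satisfy $0\leq u^\pm\leq\phi_S$. For all but finitely many $t\in(0,1)$ the polyhedra $Y\cap\{u^\pm=t\}$ have dimension at most $d-1$. For such $t$ the functions
\[
h^+=\max(h,\,u^+-t)\quad\text{and}\quad h^-=\min(h,\,t-u^-)
\]
are admissible; in case (b) this uses that $u^+=0$ where $x\leq-1$ and $u^-=0$ where $x\geq1$. Their zero sets in $Y$ are
\[
Z_{h^\pm}=\bigl(Z\cap\{u^\pm\leq t\}\bigr)\cup\bigl(Y\cap\{u^\pm=t\}\cap\{\pm h<0\}\bigr).
\]
From $m(Z)\leq m(Z_{h^\pm})+\delta$ we obtain
\[
m\bigl(Z\cap\{u^\pm>t\}\bigr)\leq m\bigl(Y\cap\{u^\pm=t\}\cap\{\pm h<0\}\bigr)+\delta.
\]
Multiply this by $2t$ and integrate over $t\in(0,1)$. By the coarea formula, with the gradient taken along $Y$,
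\[
\int_Z(u^\pm)^2G_w\,d\vol_{d-1}\leq\int_{Y\cap\{\pm h<0\}}2u^\pm|\nabla u^\pm|\,G_w\,d\vol_d+\delta.
\]
Now add the two inequalities. The domains on the right are disjoint and $u^\pm|\nabla u^\pm|\leq L\phi_S$, so
\[
\int_Z\bigl((u^+)^2+(u^-)^2\bigr)G_w\,d\vol_{d-1}\leq2L\int_Y\phi_SG_w\,d\vol_d+2\delta\leq2\left(LA+\frac{\delta}{\inf w}\right)w(S).
\]
In case (a) we have $(u^+)^2+(u^-)^2=2\phi_S^2$. In case (b) at every point one of $u^\pm$ equals $\phi_S$, so this sum is at least $\phi_S^2$. For small enough $\delta$ both claims follow from Lemma~\ref{lemma:square}.
\end{proof}

Next we describe where the cuts are made in Theorems~\ref{theorem:cup} and~\ref{theorem:vertices}. Choose a real $n$-cycle $z$ of the given complex on which $\alpha_1\smile\ldots\smile\alpha_n$ does not vanish. It suffices to prove these theorems for the finite $n$-dimensional subcomplex $K$ formed by the simplices of $z$ and their faces. Integral classes span $H^1(K;\R)$, so by multilinearity we may assume that the $\alpha_i$ are integral.

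These classes define a map $K\to T^n$ that sends $[z]$ to $r[T^n]$ with $r\neq0$. Pulling back $\R^n\to T^n$, we get a $\Z^n$-covering $\widetilde K\to K$ and a proper equivariant map
\[
x=(x_1,\ldots,x_n)\colon\widetilde K\to\R^n.
\]
After an equivariant linear homotopy, $x$ is affine on the simplices. Let $\Z^d\subseteq\Z^n$ be spanned by the first $d$ basis vectors and put $K_d=\widetilde K/\Z^d$. This gives a tower of infinite cyclic coverings
\[
\widetilde K=K_0\to K_1\to\ldots\to K_n=K.
\]
The function $x_d$ descends to $K_{d-1}$. For a compact $Y\subseteq K_d$ we denote its preimage in $K_{d-1}$ by $\widehat Y$. Note that $x_d$ is proper on $\widehat Y$.

\begin{lemma}
\label{lemma:zero}
Let $h_1,\ldots,h_n\colon\widetilde K\to\R$ be continuous, and suppose that for some $R>0$ we have $h_ix_i>0$ wherever $|x_i|\geq R$. Then $h_1,\ldots,h_n$ have a common zero.
\end{lemma}

\begin{proof}
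Lift $z$ to a locally finite cycle $\widetilde z$ in $\widetilde K$. Its image under $x$ covers a generic point of $\R^n$ with total multiplicity $r$. Let $c$ be the finite part of $\widetilde z$ made of the simplices that meet $x^{-1}([-R,R]^n)$. The support of $\partial c$ does not meet this preimage, and $x_*\partial c$ is $r$ times a generator of $\widetilde H_{n-1}(\R^n\setminus\{0\};\R)$. At each point of this support $h_ix_i>0$ for some $i$, so there the linear homotopy between $x$ and $h=(h_1,\ldots,h_n)$ avoids the origin. Thus $h_*\partial c$ does not bound in $\R^n\setminus\{0\}$, and $h$ has to vanish somewhere on $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:cup}]
Let $D$ be the largest number of $n$-simplices of $K$ at a vertex, and fix $\epsilon>0$. Starting from $Y_n=K$, we construct non-empty compact polyhedra $Y_d\subseteq K_d$ with $\dim Y_d\leq d$.

Given $Y_d$ with $d\geq1$, take $w$ from Lemma~\ref{lemma:weight} and lift it to $V(\widehat Y_d)$. The lift takes finitely many values, so its infimum is positive. The covering maps the open star of a vertex bijectively onto the open star of its image and preserves volumes. Hence the hypothesis of Lemma~\ref{lemma:cut} holds for $\widehat Y_d\subseteq K_{d-1}$ and $x_d$, with $A=\lambda_d(Y_d)+\epsilon$. Part (a) gives a cut $h_d\colon K_{d-1}\to\R$ such that $Y_{d-1}:=\widehat Y_d\cap\{h_d=0\}$ satisfies
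\[
\lambda_{d-1}(Y_{d-1})\leq\frac{eL}{2}\bigl(\lambda_d(Y_d)+\epsilon\bigr)+\epsilon.
\]
The preimage of $Y_{d-1}$ in $\widetilde K$ is the common zero set of the pullbacks of $h_d,\ldots,h_n$. It is non-empty by Lemma~\ref{lemma:zero}, applied to $x_1,\ldots,x_{d-1},h_d,\ldots,h_n$.

Combine the $n$ inequalities with Lemma~\ref{lemma:ends} and let $\epsilon\to0$. We obtain
\[
\frac1{n+1}\leq\left(\frac{e\sqrt{n+1}}{4}\right)^n\frac{D}{n!\sqrt{n+1}},
\]
and therefore
\begin{equation}
\label{equation:final}
D\geq\left(\frac4e\right)^n\frac{n!}{(n+1)^{(n+1)/2}}\geq\left(\frac{4\sqrt n}{e^2}\right)^n.
\end{equation}
The last step uses $n!\geq\sqrt{2\pi n}\,(n/e)^n$ and $(n+1)^{n+1}\leq e(n+1)n^n\leq2\pi n\cdot n^n$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{theorem:main}]
A $\Z^n$-invariant triangulation $\mathcal T$ has finitely many orbits of simplices. Take an integer $k$ larger than the diameters of all of them. Then $\mathcal T/k\Z^n$ is a simplicial cell complex homeomorphic to $T^n$. By Theorem~\ref{theorem:cup}, some vertex of this quotient, and hence some vertex $v$ of $\mathcal T$, lies in at least $(4\sqrt n/e^2)^n$ simplices of dimension $n$. At most $n+1$ translates of one simplex have $v$ as a vertex, and the bound follows.
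\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:bounded}]
Rescale so that all the diameters are at most $1$. Let $K$ be a finite subcomplex containing the cube $[-2,2]^n$. Let $x\colon K\to\R^n$ be the map that fixes the vertices and is affine on the simplices. Each $x_i$ varies by at most $1$ on every simplex, and $|x(p)-p|\leq1$ for all $p\in K$. So $\pm x_i\geq1$ on the facet $\{p_i=\pm2\}$ of the cube. By the Poincar\'e--Miranda theorem, any continuous functions $h_1,\ldots,h_n$ on $K$ with $h_ix_i>0$ wherever $|x_i|\geq1$ have a common zero.

Now repeat the proof of Theorem~\ref{theorem:cup} inside $K$, with no coverings. That is, put $Y_n=K$ and $Y_{d-1}=Y_d\cap\{h_d=0\}$, where $h_d$ is given by Lemma~\ref{lemma:weight} and Lemma~\ref{lemma:cut}(b) for $Y_d$ and $x_d$. These polyhedra are non-empty by the previous paragraph. Each step costs a factor $eL$ in place of $eL/2$, so the bound \eqref{equation:final} gets divided by $2^n$.
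\end{proof}

For Theorem~\ref{theorem:vertices} we run the same descent on the $1$-skeleton. The largest eigenvalue of a weighted graph takes the place of $\lambda$, and minimal edge cuts take the place of minimal hypersurfaces. As in Cheeger's inequality, level sets lead from cuts to eigenvalues. They show that we can raise the weights on a minimal cut and lower the other weights by a smaller factor, while keeping the bound on the eigenvalue.

\begin{proof}[Proof of Theorem~\ref{theorem:vertices}]
Now $K$ and all the $K_d$ are simplicial complexes. Let $\Delta$ be the largest number of neighbors of a vertex of $K$. We construct finite subcomplexes $Y_d\subseteq K_d$ with positive weights $a_d$ on their edges, such that
\begin{equation}
\label{equation:eigenvalue}
2\sum_{uv}a_d(uv)f(u)f(v)\leq\Delta\sum_vf(v)^2
\end{equation}
for every function $f\geq0$ on the vertices of $Y_d$. Sums over $uv$ are taken over unoriented edges. We start with $Y_n=K$ and $a_n=1$.

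Suppose that $Y_d$ and $a_d$ are given. The Perron--Frobenius theorem, applied to each connected component, gives a positive function $w$ with $\sum_ua_d(uv)w(u)\leq\Delta w(v)$ for all $v$. Lift $a_d$ and $w$ to $\widehat Y_d$ and put $c(uv)=a_d(uv)w(u)w(v)$. Then
\begin{equation}
\label{equation:degree}
\sum_uc(uv)\leq\Delta w(v)^2\quad\text{for every vertex $v$ of }\widehat Y_d.
\end{equation}

Consider the sets $S$ of vertices of $K_{d-1}$ that, for some $R$, contain all vertices with $x_d\geq R$ and none with $x_d\leq-R$. Call an edge of $\widehat Y_d$ \emph{cut} if exactly one of its ends is in $S$; there are finitely many such edges. Choose $S=S_d$ to minimize the sum of $c$ over the cut edges. The minimum exists because $c$ is positive and takes finitely many values.

Let $U$ be a finite set of vertices of $\widehat Y_d$. Comparing $S_d$ with $S_d\setminus U$ and with $S_d\cup U$, and adding the two inequalities, we get
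\[
\sum_{uv\text{ cut}}c(uv)\bigl(1_U(u)+1_U(v)\bigr)\leq\sum_{uv\text{ uncut}}c(uv)\bigl|1_U(u)-1_U(v)\bigr|.
\]
Let $g\geq0$ be a finitely supported function. Integration over $U=\{g^2>s\}$, $s>0$, shows that the same inequality holds with $g^2$ in place of $1_U$. Using \eqref{equation:degree} and then one half of this inequality, we find
\begin{align*}
\Delta\sum_vw(v)^2g(v)^2&\geq\sum_{uv}c(uv)\bigl(g(u)^2+g(v)^2\bigr)\\
&\geq\frac32\sum_{uv\text{ cut}}c(uv)\bigl(g(u)^2+g(v)^2\bigr)\\
&\qquad+\sum_{uv\text{ uncut}}c(uv)\Bigl(g(u)^2+g(v)^2-\frac12\bigl|g(u)^2-g(v)^2\bigr|\Bigr)\\
&\geq3\sum_{uv\text{ cut}}c(uv)g(u)g(v)+\sqrt3\sum_{uv\text{ uncut}}c(uv)g(u)g(v),
\end{align*}
where the last step uses $s^2+t^2\geq 2st$ and $\frac12s^2+\frac32t^2\geq\sqrt3\,st$.

Let $Y_{d-1}$ consist of the simplices of $\widehat Y_d$ that have vertices both in $S_d$ and outside of it, together with their faces. On its edges put
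\[
a_{d-1}(uv)=\begin{cases}\frac32\,a_d(uv)&\text{if $uv$ is cut,}\\[2pt] \frac{\sqrt3}2\,a_d(uv)&\text{otherwise.}\end{cases}
\]
The estimate above, for $g=f/w$, is exactly \eqref{equation:eigenvalue} for $Y_{d-1}$.

When the construction is complete, pull all the sets $S_d$ back to $\widetilde K$. Lemma~\ref{lemma:zero}, applied to the functions $\phi_{S_d}-\frac12$, gives a point $y$ with $\phi_{S_d}(y)=\frac12$ for all $d$. The smallest simplex $\sigma$ containing $y$ has vertices on both sides of every $S_d$. By descending induction its image in $K_d$ belongs to $Y_d$, and so $\sigma$ belongs to $Y_0$.

Pick two vertices of $\sigma$ independently, with probabilities $\phi_v(y)$. Each $S_d$ separates them with probability $\frac12$. Hence some edge $uv$ of $\sigma$ is cut at least $n/2$ times, and
\[
a_0(uv)\geq\left(\frac32\cdot\frac{\sqrt3}2\right)^{n/2}=\left(\frac{27}{16}\right)^{n/4}.
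\]
On the other hand, \eqref{equation:eigenvalue} for $f=1_{\{u,v\}}$ says that $a_0(uv)\leq\Delta$.
\end{proof}

\section{Small triangulations of the cube and of $T^n$}
\label{section:constructions}

Assign a height $\omega_v\in\R$ to each $v\in\{0,1\}^n$. The lower faces of the convex hull of the points $(v,\omega_v)$ project to a subdivision of the cube, called \emph{regular}; see \cite[Chapter 2]{DRS}. If $\omega$ avoids a certain finite union of hyperplanes, then this subdivision is a triangulation. In that case affinely independent vertices $v_0,\ldots,v_n$ span one of its simplices if and only if the affine function $\ell$ with $\ell(v_i)=\omega_{v_i}$ satisfies $\ell(v)<\omega_v$ at all the other vertices.

We take the heights to be independent random variables with
\[
\Pr(\omega_v>t)=\exp(-e^t),
\]
so that their density is $e^t\exp(-e^t)$. Up to sign this is the Gumbel distribution, familiar from the Gumbel-max sampling trick. The computation below is modeled on the classical one for the Delaunay triangulation of a Poisson process, which has $n^{n/2}e^{O(n)}$ top-dimensional simplices per vertex on average, see \cite[Section 10.2]{SW}.

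\begin{proof}[Proof of Theorem~\ref{theorem:cube}]
Almost surely we get a triangulation. Let $M$ be the number of its $n$-simplices. It is enough to bound $\E M$.

For $v_0,\ldots,v_n\in\{0,1\}^n$, let $J(v_0,\ldots,v_n)$ be the absolute value of the determinant with the rows $(1,v_i)$. For $\xi\in\R^n$ put
\[
Q(\xi)=\sum_{v\in\{0,1\}^n}e^{\xi\cdot v}\quad\text{and}\quad p_\xi(v)=\frac{e^{\xi\cdot v}}{Q(\xi)}.
\]
Suppose that $v_0,\ldots,v_n$ are affinely independent. Parametrize their heights by $(b,\xi)\in\R\times\R^n$, setting $\omega_{v_i}=b+\xi\cdot v_i$. The Jacobian of this substitution is $J=J(v_0,\ldots,v_n)$. So the probability that these vertices span a simplex of the triangulation is
\[
J\int_{\R^n}\int_\R\left(\prod_{i=0}^ne^{b+\xi\cdot v_i}\right)\exp\bigl(-e^bQ(\xi)\bigr)\,db\,d\xi=n!\,J\int_{\R^n}\prod_{i=0}^np_\xi(v_i)\,d\xi.
\]
The formula also holds for affinely dependent vertices, since then $J=0$. Summing over all ordered tuples counts every simplex $(n+1)!$ times, so
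\begin{equation}
\label{equation:expectation}
\E M=\frac1{n+1}\int_{\R^n}\E_\xi J\,d\xi,
\end{equation}
where $\E_\xi$ is the expectation over independent $v_0,\ldots,v_n$ with distribution $p_\xi$.

Under $p_\xi$ the coordinates of $v$ are independent, and the $j$th one has variance
\[
\frac{e^{\xi_j}}{(1+e^{\xi_j})^2}=\frac1{4\cosh^2(\xi_j/2)}.
\]
Expanding $J^2$ by the Leibniz formula, we see that $\E_\xi J^2$ is $(n+1)!$ times the determinant of the matrix of second moments of the vector $(1,v)$. That determinant equals the determinant of the covariance matrix of $v$, which is the product of the variances. Therefore
\[
\E_\xi J\leq\sqrt{\E_\xi J^2}=\sqrt{(n+1)!}\,\prod_{j=1}^n\frac1{2\cosh(\xi_j/2)}.
\]
As $\int_\R\frac{dt}{2\cosh(t/2)}=\pi$, formula \eqref{equation:expectation} gives
\[
\E M\leq\frac{\pi^n\sqrt{(n+1)!}}{n+1}=\pi^n\sqrt{\frac{n!}{n+1}}.\qedhere
\]
\end{proof}

Opposite facets of the cube need not be triangulated in the same way, so we pass to $\R^n$ by reflections rather than by translations.

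\begin{proposition}
\label{proposition:reflection}
There is a geometric $2\Z^n$-invariant triangulation $\mathcal T$ of $\R^n$ with at most $(2\pi)^n\sqrt{\frac{n!}{n+1}}$ orbits of $n$-simplices. The quotient $\mathcal T/4\Z^n$ is a triangulation of $T^n$ with $4^n$ vertices and at most $(4\pi)^n\sqrt{\frac{n!}{n+1}}$ simplices of dimension $n$.
\end{proposition}

\begin{proof}
Fold $\R^n$ onto $[0,1]^n$ by replacing each coordinate with its distance to $2\Z$. This map is $2\Z^n$-invariant and is an isometry on every unit cube of the integer grid. Let $\mathcal T$ be the pullback of the triangulation from Theorem~\ref{theorem:cube}. Two grid cubes induce the same triangulation on their common face, so $\mathcal T$ is a triangulation of $\R^n$. There are $2^n$ grid cubes modulo $2\Z^n$ and $4^n$ modulo $4\Z^n$, which gives both counts.

Along an edge of $\mathcal T$ each coordinate changes by at most $1$. So a path joining two different vertices of one $4\Z^n$-orbit has at least $4$ edges, and $\mathcal T/4\Z^n$ is a simplicial complex.
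\end{proof}

Scaling $\mathcal T$ by $\frac12$ proves the upper bound in Theorem~\ref{theorem:main}. Proposition~\ref{proposition:reflection} also shows that Theorems~\ref{theorem:cup} and~\ref{theorem:bounded} are sharp up to an exponential factor, even among simplicial complexes.

\end{document}
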